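\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Out}{\mathrm{Out}}
\newcommand{\PSL}{\mathrm{PSL}}\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GF}{\mathrm{GF}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\CC}{\mathcal C}\newcommand{\ov}{\overline}

\title{Finite groups whose conjugacy classes have distinct sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
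\begin{abstract}
The $S_3$-conjecture asserts that $\Sym(3)$ is the only non-trivial finite group in which no two conjugacy classes have the same size. We prove the conjecture.
\end{abstract}
\maketitle

\section{Introduction}

The sizes of its conjugacy classes say a good deal about a finite group, but they seldom suffice to tell the classes apart. In $\Sym(3)$, with classes of sizes $1$, $2$ and $3$, they do. We ask whether this happens in any other group.

\begin{definition}
A finite group is an \emph{ah-group} (an anti-homogeneous group) if its conjugacy classes have pairwise distinct sizes.
\end{definition}

The $S_3$-conjecture, which goes back to Markel \cite{Markel} in 1973, predicts that there are no further non-trivial examples. Our main result confirms this.

\begin{theoremA}
Suppose that $G$ is a non-trivial ah-group. Then $G\cong\Sym(3)$.
\end{theoremA}

Markel proved the conjecture for supersoluble groups. For soluble groups it was proved by Zhang \cite{Zhang} and, independently, by Kn\"orr, Lempken and Thielcke \cite{KLT}, and we use their theorem. Arad, Muzychuk and Oliver \cite{AMO} restricted the non-abelian part of the socle of an ah-group. The recent paper of Zhou and Gorshkov \cite{ZG} is devoted to ah-groups which are $\{2,3,5\}$-groups. We include an argument for those groups, which does not depend on \cite{ZG}, but our contribution is the general case, with no restriction on the primes or on the socle.

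An ah-group is \emph{rational}: any two generators of a cyclic subgroup are conjugate. The non-abelian composition factors of rational groups were found by Feit and Seitz \cite{FS}. Thompson \cite{Thompson} showed that the abelian ones have order at most $11$, and Guo, Liu and Xiong have removed $7$ and $11$ in the preprint \cite{GLX}. Our proof relies on \cite{FS} and \cite{GLX}, and so on the classification of the finite simple groups.

We express rationality in the language of Parker and Rodrigues \cite{PR}. They call a triple $(K,H,V)$ \emph{immutable} when the subgroup $H$ has the same orbits as $K$ on the module $V$. They test this property on sections of $V$, at vectors with a known stabiliser, where the Frattini Argument turns it into a factorisation of $K$. In a rational group, adjoining the power maps to the conjugation maps changes no orbit, and so every chief factor carries immutable triples. Testing these at suitable points gives lower bounds for centraliser orders. On the other hand, the class equation of an ah-group writes $1$ as a sum of distinct unit fractions, and this demands many small centralisers. This use of the class equation is familiar from earlier work on the conjecture. We apply it to the elements whose order is divisible by a chosen integer, and show that the two requirements are incompatible.

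Section~\ref{sec:imm} develops the consequences of immutability, and Section~\ref{sec:class} those of the class equation. Let $p$ be the largest prime dividing the order of a minimal counterexample. In Sections~\ref{sec:two} to \ref{sec:five} we show that just one non-abelian composition factor has order divisible by $p$, treating $p\ge 11$, $p=7$ and $p=5$ in turn. Section~\ref{sec:proof} deals with the remaining configuration.

All groups are finite. We write $o(x)$ for the order of $x$ and $c_X(x)=|C_X(x)|$. For $S\subseteq X$ we put $\mu(S)=|S|/|X|$. The set of elements of $X$ of order divisible by $d$ is $X_d$. Data about individual simple groups come from \cite{ATLAS,ModAtlas}.

\section{Immutability}\label{sec:imm}

Extending the language of \cite{PR} to permutation actions, we call $(K,H,\Omega)$ \emph{immutable} if $K$ and its subgroup $H$ have the same orbits on the set $\Omega$.

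\begin{lemma}\label{lem:frattini}
Suppose that $(H\times\Gamma,H,\Omega)$ is immutable and $\omega\in\Omega$. Then $|\omega\Gamma|$ divides $|\omega H|$.
\end{lemma}
\begin{proof}
Set $K=H\times \Gamma$. The Frattini Argument gives $K=K_\omega H$, so $|\omega H|=|K:K_\omega|$. This is divisible by $|\Gamma K_\omega:K_\omega|=|\omega\Gamma|$.
\end{proof}

\begin{lemma}\label{lem:cent}
Suppose that $N$ is normal in $X$, $x\in X$ and $w=xN$. Let $s(x)$ be the order of the stabiliser in $C_{X/N}(w)$ of the class $x^N$.
\begin{enumerate}
\item $c_X(x)=|C_N(x)|\,s(x)$, and $o(w)$ divides $s(x)$.
\item $c_X(x)\ge c_{X/N}(w)$, with equality if and only if every element of $xN$ is conjugate to $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The stabiliser is $C_X(x)N/N$, which gives (i). For (ii), compare $x^X$ with the preimage of the class of $w$.
\end{proof}

For $w\in X/N$, let $\Gamma_w$ be the group of maps $x\mapsto x^j$ with $j$ coprime to $|X|$ and $j\equiv1\pmod{o(w)}$. It permutes the set $\Omega_w$ of $N$-classes contained in the coset $w$.

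\begin{lemma}\label{lem:coset}
Suppose that $X$ is rational.
\begin{enumerate}
\item Let $N$ be normal in $X$, $w\in X/N$ and $C=C_{X/N}(w)$. Then $(C\times\Gamma_w,C,\Omega_w)$ is immutable, and the length of each $\Gamma_w$-orbit divides $|C:\langle w\rangle|$.
\item If $g$ and $v$ commute and have coprime orders, then $v$ is conjugate in $C_X(g)$ to every generator of $\langle v\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x$ and $x^j$ both lie in $w$, then an element conjugating $x$ to $x^j$ maps into $C$. As $\langle w\rangle$ acts trivially on $\Omega_w$, (i) follows from Lemma~\ref{lem:frattini}. For (ii), if $v'$ generates $\langle v\rangle$, then $gv$ is conjugate to $gv'$.
\end{proof}

The first statement of the next lemma goes back to Gow \cite{Gow}. We write $\Sigma_n$ for the group of even permutations in $\Sym(n)\times\Sym(n)$.

\begin{lemma}\label{lem:symp}
Suppose that $X$ is rational and that $V$ is a chief factor of $X$ which is a $5$-group. Then $V$ is absolutely irreducible and carries a non-degenerate invariant alternating form. Moreover, $X/C_X(V)$ is not a quotient of a direct product of symmetric groups, nor of $\PSU_4(2).2$, $\Aut(\Alt(6))$ or $\Sigma_5$.
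\end{lemma}
\begin{proof}
The Brauer characters of $X$ are rational valued, so $V$ is absolutely irreducible and self-dual. The triple $(X\times\GF(5)^\times,X,V)$ is immutable. As $(2v,2v)=-(v,v)$, the invariant form is alternating.

By the theorem of Thompson and Willems (see \cite{Willems}), a group with such a module in odd characteristic has an irreducible complex character of indicator $-1$. Products of symmetric groups and $\PSU_4(2).2$ are Weyl groups, so their complex representations are realised over $\mathbb Q$. Every irreducible character of $\Sigma_5$ or $\Aut(\Alt(6))$ occurs with multiplicity $1$ in a rational representation, restricted from $\Sym(5)\times\Sym(5)$ or induced from $\Sym(6)$. Hence none of the listed groups has a character of indicator $-1$.
\end{proof}

\begin{lemma}\label{lem:80}
Suppose that $X$ is rational, $R$ is a soluble normal $\{2,3,5\}$-subgroup and $x\in X$. Assume that $c_{X/R}(xR)$ is prime to $5$, and that $c_X(x)$ is divisible by $5$ but not by $25$. Then $c_X(x)\ge 80\,o(xR)$.
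\end{lemma}
\begin{proof}
Let $\langle y\rangle$ be a Sylow $5$-subgroup of $C_X(x)$, so that $y\in R$. In a chief series of $X$ through $R$, let $V=A/B$ be the factor with $y\in A\setminus B$. The $5$-part of $x$ lies in $\langle y\rangle$, so $x$ acts on $V$ as a $5'$-element. Hence $C_V(x)$ is a non-zero non-degenerate subspace for the form in Lemma~\ref{lem:symp}, and $25$ divides $c_{X/B}(x)$.

There is therefore a chief factor $U=B_1/B_2$ with $B_1\le B$ such that $25$ divides the order of $C=C_{X/B_1}(x)$ but does not divide $c_{X/B_2}(x)$. Write $c_{X/B_2}(x)=|C_U(x)|\,s$ as in Lemma~\ref{lem:cent}. The stabiliser of order $s$ contains the images of $x$ and $y$, so $5\,o(xR)$ divides $s$. It follows that $5$ divides $|C|/s$ and does not divide $|C_U(x)|$. Now $|C|/s$ is the length of an orbit of $C$ on the $U$-classes in $xU$. These classes form an affine space over $U/[U,x]$, of size $|C_U(x)|$, on which $C$ acts by affine maps. An affine space of size $2$, $3$, $4$, $8$ or $9$ has no automorphism of order $5$. Thus $|C_U(x)|\ge16$ and $c_X(x)\ge 16s\ge80\,o(xR)$.
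\end{proof}

We close this section by recording the results of \cite[Theorem B and Corollary B.1]{FS} and \cite{GLX}.

\begin{theorem}\label{thm:factors}
A composition factor of a rational group has order $2$, $3$ or $5$, or is an alternating group, or is one of $\PSU_4(2)$, $\PSL_3(4)$, $\PSU_4(3)$, $\Sp_6(2)$ and $\Omega_8^+(2)$. The only non-abelian simple rational groups are $\Sp_6(2)$ and $\Omega_8^+(2)$.
\end{theorem}

\section{The class equation}\label{sec:class}

For the rest of the paper we assume the following.

\begin{hypothesis}\label{hyp}
The group $G$ is a counterexample to Theorem A of minimal order, and $p$ is the largest prime dividing $|G|$.
\end{hypothesis}

By \cite{KLT,Zhang}, $G$ is insoluble, and so $p\ge5$. Generators of the same cyclic subgroup have the same centraliser, so $G$ and all its quotients are rational.

For a prime $r$ and a real number $m$, let $\tau_r(m)=\sum 1/j$, where $j$ runs over the positive integers $j\ge m$ with no prime divisor greater than $r$. Then $\tau_r(1)=\prod q/(q-1)$, the product being over the primes $q\le r$, and the other values are obtained by subtracting finitely many terms. Table~\ref{tab:tau} lists upper bounds which we use without further reference.

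\begin{table}[ht]
\begin{tabular}{llll}
\hline
$\tau_3(6)<0.9167$&$\tau_3(12)<0.5139$&$\tau_3(16)<0.4306$&$\tau_3(32)<0.2338$\\
$\tau_5(4)<1.9167$&$\tau_5(5)<1.6667$&$\tau_5(6)<1.4667$&$\tau_5(12)<0.9639$\\
$\tau_7(4)<2.5417$&$\tau_7(5)<2.2917$&$\tau_7(8)<1.7822$&$\tau_7(10)<1.5461$\\
$\tau_7(12)<1.4461$&$\tau_7(14)<1.3627$&$\tau_7(25)<0.9673$&\\
\hline
\end{tabular}\vspace{2mm}
\caption{Bounds for $\tau_r(m)$.}\label{tab:tau}
\end{table}

If $X=G/N$ and $S$ is a union of conjugacy classes of $X$, we set $\CC(S)=\{c_G(g)\mid gN\in S\}$.

\begin{lemma}\label{lem:budget}
We have $\mu(S)=\sum_{c\in\CC(S)}1/c$. For each $c\in\CC(S)$ there is $x\in S$ such that $o(x)$ divides $c$, $c\ge c_X(x)$ and $c$ divides $|N|c_X(x)$. In particular, if $S\subseteq X_d$ and $c_X(x)\ge m$ for all $x\in S$, then $\mu(S)\le\tau_p(m/d)/d$.
\end{lemma}
\begin{proof}
The class of $g$ makes up a proportion $1/c_G(g)$ of $G$, and different classes have different centraliser orders. The rest follows from Lemma~\ref{lem:cent}.
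\end{proof}

\begin{lemma}\label{lem:induct}
Suppose that $G$ has a Sylow subgroup $\langle y\rangle$ of prime order. Then $C_G(y)=\langle y\rangle\times D$ with $D=1$ or $D\cong\Sym(3)$.
\end{lemma}
\begin{proof}
By the Schur--Zassenhaus Theorem, $C_G(y)=\langle y\rangle\times D$ with $|D|$ coprime to $o(y)$. For $d\in D$ we have $c_G(yd)=o(y)c_D(d)$. If $c_D(d)=c_D(d')$, then $yd$ and $yd'$ are conjugate, necessarily by an element of $C_G(y)$. Hence $D$ is an ah-group, and the minimality of $G$ applies.
\end{proof}

\section{Two non-abelian composition factors}\label{sec:two}

Until the end of Section~\ref{sec:five} we suppose that $G$ has at least two non-abelian composition factors of order divisible by $p$, counted with multiplicity. Either some chief factor contains two of them, or two chief factors are non-abelian simple of order divisible by $p$. Factoring out the centraliser of the one chief factor, or the intersection of the centralisers of the two, we obtain the following situation.

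\begin{hypothesis}\label{hyp2}
The quotient $X=G/N$ has a normal subgroup $M=T_1\times\dots\times T_k$ with $C_X(M)=1$, where each $T_i$ is non-abelian simple of order divisible by $p$. Either
\begin{enumerate}
\item[(a)] $k\ge2$ and $X$ permutes the factors $T_i\cong T$ transitively; or
\item[(b)] $k=2$ and both factors are normal in $X$.
\end{enumerate}
\end{hypothesis}

Set $Y=X/M$, let $B$ be the kernel of the action of $Y$ on the factors, and put $Q=Y/B$. Let $x\in X$ and $w=xM$, and suppose that $x$ has cycles of lengths $\ell_1,\dots,\ell_t$ on the factors. Choose a factor in each cycle and let $a_i$ be the automorphism induced on it by $x^{\ell_i}$. We call the $a_i$ the \emph{cycle products} of $x$. For an automorphism $a$ of a simple group $T$, put $c(a)=|C_T(a)|$ and let $o^*(a)$ be the order of $a$ in $\Out(T)$. Then
\begin{equation}\label{eq:cycle}
o(x)=\lcm_i\big(\ell_i\,o(a_i)\big),\quad o(w)=\lcm_i\big(\ell_i\,o^*(a_i)\big),\quad c_X(x)=s(x)\prod_ic(a_i)\ge o(w)\prod_ic(a_i).
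\end{equation}
The class $x^M$ is determined by $w$ and the classes of the $a_i$ under inner automorphisms. When $x$ is chosen uniformly from the coset $w$, the $a_i$ are independent, and each is uniformly distributed in a coset of the group of inner automorphisms.

Call $a$ \emph{isolated} if no other $T$-class in $aT$ has the same values of $o(a)$ and $c(a)$. Suppose that all the $a_i$ are isolated, and that either (b) holds or all the pairs $(o(a_i),c(a_i))$ are equal. Then $C_Y(w)$ fixes $x^M$, and so
\begin{equation}\label{eq:stable}
c_X(x)=c_Y(w)\prod_ic(a_i).
\end{equation}

By Theorem~\ref{thm:factors}, if $p\ge11$ then the $T_i$ are alternating groups. For $p\le7$ the candidates are in Table~\ref{tab:simple}. There $e(T)$ is an upper bound for the proportion of elements of odd order in any coset of $T$ in $\Aut(T)$, and an asterisk marks the elements which are not isolated. In addition, $c(a)\ge4$ if $o^*(a)\in\{3,4\}$, and $c(a)\ge2$ if $o^*(a)=6$. No other values of $o^*(a)$ greater than $2$ occur.

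\begin{table}[ht]
\begin{tabular}{ccccc}
\hline
$p$&$T$&$e(T)$&Values $c(a)<12$ with $a\in T$&Lower bound for $c(a)$, $o^*(a)=2$\\
\hline
$5$&$\Alt(5)$&$3/4$&$3,\ 4,\ 5^*$&$2$\\
&$\Alt(6)$&$5/8$&$4,\ 5^*,\ 8,\ 9^*$&$2$\\
&$\PSU_4(2)$&$0.454$&$5,\ 8,\ 9^*$&$4$\\
\hline
$7$&$\Alt(7)$&$5/8$&$4,\ 5,\ 7^*,\ 9$&$3$\\
&$\Alt(8)$&$0.547$&$6,\ 7^*,\ 8$&$4$\\
&$\Alt(9)$&$0.547$&$6,\ 7,\ 9^*$&$4$\\
&$\Alt(10)$&$0.493$&$8,\ 9^*$&$5$\\
&$\PSL_3(4)$&$0.797$&$5^*,\ 7^*,\ 9$&$3$\\
&$\PSU_4(3)$&$0.649$&$5,\ 7^*,\ 8$&$4$\\
&$\Sp_6(2)$&$0.366$&$7,\ 9,\ 10$&--\\
&$\Omega_8^+(2)$&$0.467$&$7$&$6$\\
\hline
\end{tabular}\vspace{2mm}
\caption{The simple groups with $p\le 7$.}\label{tab:simple}
\end{table}

Every non-abelian simple group $T$ in Theorem~\ref{thm:factors} which is not rational has a pair of classes interchanged by the power maps. We call the elements of such classes \emph{irrational}. Examples are the elements of order $5$ in $\Alt(5)$ and $\PSL_3(4)$, those of order $7$ in $\Alt(7)$, $\PSL_3(4)$ and $\PSU_4(3)$, and those of order $9$ in $\PSU_4(3)$.

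\begin{lemma}\label{lem:top}
Assume Hypothesis~\ref{hyp2}.
\begin{enumerate}
\item If $Y\ne1$, then at most half of the elements of $Y$ have odd order. If $k=2$, the proportion is $1/|Y|_2$.
\item At least half of the elements of $X$ have two or more cycles.
\item If $T_1$ is not rational and $k\le4$, then $|B|$ is even. If $k=2$ and $T_1$ and $T_2$ have irrational elements of coprime orders, then $4$ divides $|B|$.
\item Suppose that (a) holds, $k=2$ and $T$ is not rational. Then $c_Y(w)\ge4$ for all $w\in Y$. If $T=\Alt(n)$ with $n\ne6$, then $X$ is $\Sym(n)\wr\Sym(2)$ or its subgroup $\Sigma_n{:}\Sym(2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A non-trivial rational group maps onto $\Sym(2)$, $\Sp_6(2)$ or $\Omega_8^+(2)$, so at most half of its elements have odd order. Each $\Out(T_i)$ has a normal $2$-complement, hence so has $B$, and so has $Y$ when $k=2$. This gives (i). A $k$-cycle in $Q$ is an odd permutation if $k$ is even and has odd order if $k$ is odd, and (ii) follows.

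Suppose that the coordinates of $x\in M$ have distinct orders. An element conjugating $x$ to a generator of $\langle x\rangle$ then normalises every factor. By Lemma~\ref{lem:frattini}, the length of the $\Gamma_1$-orbit of $x^M$ divides $|B|$. Choosing irrational coordinates gives (iii). In (iv), $Y$ has a normal $2$-complement and $|Y|_2\ge4$, so $c_Y(w)\ge|Y:Y'|\ge4$. For the last statement, $Y$ is a subgroup of $2\wr 2$ of order at least $4$ which moves the factors, and it is not cyclic as it is rational.
\end{proof}

\section{Alternating groups of degree at least $11$}\label{sec:alt}

In this section Hypothesis~\ref{hyp2} holds with $p\ge11$. Let $T_1=\Alt(n)$, where in case (b) $n$ is the smaller of the two degrees. Then $p$ is the largest prime not exceeding $n$. The first formula in the next lemma is due to Erd\H os and Tur\'an \cite{ET}, and the lemma holds for every $n\ge2$.

\begin{lemma}\label{lem:ET}
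Let $q$ be a prime power, $m=\lfloor n/q\rfloor$,
$$\alpha_q=\prod_{j=1}^m\Big(1-\frac1{jq}\Big)\quad\text{and}\quad\delta_q=\prod_{j=1}^m\Big(1-\frac{q-1}{jq}\Big).$$
The proportion of elements of $\Sym(n)$ of order not divisible by $q$ is $\alpha_q$. The proportions in $\Alt(n)$ and in the other coset are $\alpha_q+(-1)^{qm}\delta_q$ and $\alpha_q-(-1)^{qm}\delta_q$ if $n\equiv0,1\pmod q$, and otherwise both are $\alpha_q$.
\end{lemma}
\begin{proof}
The exponential generating function for the permutations with no cycle of length divisible by $q$ is $(1-z^q)^{1/q}/(1-z)$. When they are weighted by their signs it is $(1+z)(1-(-z)^q)^{-1/q}$. Compare coefficients.
\end{proof}

Let $b_q$ be the larger of the two proportions. Since $\alpha_q$ and $\delta_q$ do not increase with $n$, we have
$$\begin{array}{ll}
b_2\le0.493,\ b_3\le0.597,\ \alpha_3\le0.494&(n\ge11);\\
b_2\le0.419,\ b_3\le0.548,\ \alpha_3\le0.423&(n\ge15);\\
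b_2\le0.371&(n\ge19);\\
b_3\le0.457,\ b_4\le0.585&(n\ge24);\\
b_3\le0.379,\ b_4\le0.504,\ b_5\le0.603,\ \delta_3\le0.067,\ \delta_5\le0.041&(n\ge40).
\end{array}$$
In case (b) these bounds apply to both factors, and we let $b_q$ be the larger of the two values. Suppose that $w\in Y$ has $t$ cycles. By \eqref{eq:cycle}, the proportion of the coset $w$ which lies in $X_d$ is at least
\begin{equation}\label{eq:prob}
1-\sum_q b_q^{\,t},
\end{equation}
where $q$ runs over the prime powers which exactly divide $d$ and do not divide $o(w)$.

A centraliser in $\Sym(n)$ has order at least $n-1$, and order at least $2(n-3)$ unless the element is a cycle of length $n$ or $n-1$. Hence $c(a)\ge(n-1)/2$ always, and $c(a)\ge n-3$ for even $a$. By \eqref{eq:cycle},
\begin{equation}\label{eq:size}
c_X(x)\ge k(n-3)\ \text{ if }t=1,\qquad c_X(x)\ge(n-1)^2/2\ \text{ if }t\ge2.
\end{equation}

\begin{lemma}\label{lem:large}
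We have $n\le23$.
\end{lemma}
\begin{proof}
Let $S_d$ be the set of elements of $X_d$ with at least two cycles. We bound $\mu(S_d)$ from below by Lemma~\ref{lem:top}(ii) and \eqref{eq:prob}, and from above by Lemma~\ref{lem:budget} and \eqref{eq:size}.

Suppose that $24\le n\le39$. Then $\mu(S_{12})\ge(1-b_3^2-b_4^2)/2>0.224$. As $(n-1)^2/24>n-2$, we have $\mu(S_{12})\le\tau_p(n-1)/12$. Each of $\tau_{23}(23)$, $\tau_{29}(28)$, $\tau_{31}(30)$ and $\tau_{37}(36)$ is less than $2.59$. So $\mu(S_{12})<0.216$, a contradiction.

Now let $n\ge40$ and $L=\log n$. By \cite[(3.30)]{RS}, $\tau_p(1)<1.782(L+1/L)$. Assume first that $L<8$. Then $\mu(S_{60})\ge(1-b_3^2-b_4^2-b_5^2)/2>0.119$. Put $m=(n-1)^2/120$. If $n<122$, then $\tau_p(m)\le\tau_p(13)<5.9$. If $n\ge122$, then $m\ge n$ and $\tau_p(m)\le\tau_p(1)-L<6.5$. So $\mu(S_{60})<0.109$, a contradiction.

Finally assume that $L\ge8$, and let $q\ge8$ be the power of $2$ with $L/2<q\le L$. For every prime power $u$ we have $\alpha_u\le(n/u)^{-1/u}$, and also $\delta_q\le1/q$. This gives $b_3\le0.17$, $b_5\le0.32$ and $b_q\le e^{-1}8^{1/8}+1/8<0.603$. Hence $\mu(S_{15q})>0.25$, whereas $\tau_p(1)/(15q)<0.242$. This is our final contradiction.
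\end{proof}

\begin{proposition}\label{prop:eleven}
Hypothesis~\ref{hyp2} does not hold with $p\ge11$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:large}, $11\le p\le n\le23$. We use the following upper bounds.
$$\begin{array}{l|ccccc}
p&11&13&17&19&23\\\hline
\tau_p((p-3)/2)&2.98&3.14&3.09&3.26&3.29\\
\tau_p(2(p-3)/3)&2.53&2.77&2.72&2.92&2.94\\
\tau_p(3(p-3))&1.32&1.45&1.48&1.64&1.67\\
\tau_p(7(p-3)/2)&1.20&1.35&1.39&1.51&1.56
\end{array}$$

Suppose that $k\ge6$. An element with two cycles has $o(w)\ge3$, so \eqref{eq:cycle} gives $c_X(x)\ge3(n-1)^2/4\ge7(n-3)$ whenever $t\ge2$. If $k$ is even, then elements of odd order have $t\ge2$, and $\mu(X_2)\ge1-b_2^2/2>0.87$ by Lemma~\ref{lem:top}(i). But Lemma~\ref{lem:budget} and the third row give $\mu(X_2)<0.84$. If $k$ is odd, then $\mu(X_2)\ge1-b_2/2$. This exceeds $0.75$, and exceeds $0.81$ when $p\ge19$, contrary to the fourth row.

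Suppose that $3\le k\le5$. By \eqref{eq:size} and the first row, $\mu(X_6)<0.55$. Being rational and transitive, $Q$ is $\Sym(k)$, or $k=4$ and $Q$ is $2^2$ or dihedral of order $8$. For $d=6$, the bound \eqref{eq:prob} is at least $0.507$ for cycle type $(3)$ and $0.403$ for type $(4)$. It is at least $0.643$ when $t=2$, equals $1$ for type $(3,2)$, and is at least $0.667$ when $t\ge3$. So, for $k=3,4,5$ respectively, $\mu(X_6)$ is at least
$$\frac{0.507+2\cdot0.643}{3},\qquad\frac{0.403+3\cdot0.643}{4},\qquad\frac{30\cdot0.643+20+46\cdot0.667}{120}.$$
Each of these exceeds $0.58$, a contradiction.

Hence $k=2$. Let $S$ consist of the $x\in X_6$ with $c_X(x)\ge4(n-3)$. By the second row, $\mu(S)\le0.49$. In case (b), $S=X_6$ and $|Y|$ is even, so $\mu(S)\ge1-b_3^2-b_2^2/2>0.52$. Therefore (a) holds, and $X$ is one of the two groups in Lemma~\ref{lem:top}(iv). In both, an element with a single cycle product $a$ has $c_X(x)=2c_{\Sym(n)}(a)$. So an element of $X_6\setminus S$ has $t=1$, and $a$ is a cycle of length $n$ or $n-1$ divisible by $3$.

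If $X=\Sym(n)\wr\Sym(2)$, then
$$\mu(S)\ge1-\alpha_3/2-(\alpha_3^2+\alpha_2^2)/2-1/24>0.55,$$
where $\alpha_2=b_2/2$. So $X=\Sigma_n{:}\Sym(2)$. Let $\beta$ and $\beta'$ be the proportions of elements of order prime to $3$ in $\Alt(n)$ and in the other coset. Then $\beta,\beta'\le b_3$, $\beta+\beta'=2\alpha_3$ and
$$\mu(X_6)\ge1-\beta/2-(\beta^2+\beta'^2+b_2^2)/4.$$
If $n\le14$, this exceeds $0.51$, and $S=X_6$ because the even cycles in question have length $11$ or $13$. If $n\ge15$, it exceeds $0.58$, and $\mu(X_6\setminus S)\le1/15$. In both cases $\mu(S)>0.49$, a contradiction.
\end{proof}

\section{The prime $7$}\label{sec:seven}

Here Hypothesis~\ref{hyp2} holds with $p=7$. From \eqref{eq:cycle} and Table~\ref{tab:simple} we read off the following bounds for an element $x$ with at least two cycles. If $k\ge4$, then $c_X(x)\ge32$. If $k=3$, then $c_X(x)\ge24$. If $k=2$, then $c_X(x)\ge24$ unless, up to order,
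\begin{equation}\label{eq:exceptions}
(c(a_1),c(a_2))=(3,3),\quad\text{or}\quad x\in M\text{ and }(c(a_1),c(a_2))\in\{(4,4),(4,5)\}.
\end{equation}
In the first of these cases $c_X(x)\ge18$.

\begin{lemma}\label{lem:7b}
Case (a) of Hypothesis~\ref{hyp2} holds.
\end{lemma}
\begin{proof}
Assume (b). If one factor is $\PSL_3(4)$ and the other is $\Alt(7)$, $\PSL_3(4)$ or $\PSU_4(3)$, then $4$ divides $|Y|$ by Lemma~\ref{lem:top}(iii). If either factor is not rational, then $|Y|$ is even. Table~\ref{tab:simple} now gives
$$\mu(X_2)\ge1-e(T_1)e(T_2)/|Y|_2>0.78$$
in all cases. Suppose that $x\in M$ is as in \eqref{eq:exceptions}, so that $T_1=\Alt(7)$. Either \eqref{eq:stable} applies, or $T_2=\PSL_3(4)$ and $s(x)\ge|Y|/2$. In both cases $s(x)\ge2$ and $c_X(x)\ge32$. An element of the first kind in \eqref{eq:exceptions} with $c_X(x)<24$ has order $6$. So the only possible member of $\CC(X_2)$ below $24$ is $18$, and $\mu(X_2)\le1/18+\tau_7(12)/2<0.779$. This is a contradiction.
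\end{proof}

\begin{lemma}\label{lem:7k}
We have $k=2$.
\end{lemma}
\begin{proof}
Write $e=e(T)$. Suppose that $k\ge5$. As $\tau_7(25)<1$, some $x$ has $c_X(x)\le24$. It has a single cycle, and \eqref{eq:cycle} forces $T=\Alt(7)$ and $k\le6$. All centralisers in $X$ then have order at least $20$, so $\mu(X_2)\le\tau_7(10)/2<0.774$. But $\mu(X_2)\ge1-e^2/2>0.8$ if $k=6$. If $k=5$, then $Q=\Sym(5)$ and $\mu(X_2)\ge1-e/5-7e^3/40>0.8$.

Suppose that $k=4$. An element with a single cycle has order divisible by $4$. So the only possible member of $\CC(X_2)$ below $20$ is $16$, and this requires $T=\Alt(7)$. As $Q$ is a $2$-group or $\Sym(4)$, we have $\mu(X_2)\ge1-e^2/3-e^4/24$. If $T\ne\PSL_3(4)$, this exceeds $0.85>1/16+\tau_7(10)/2$. If $T=\PSL_3(4)$, then $|B|$ is even, so at most half of the elements of $B$ have odd order. Then $\mu(X_2)\ge1-e^2/3-e^4/48>0.779>\tau_7(10)/2$.

Suppose that $k=3$, so that $Q=\Sym(3)$. If $e\le0.547$, then $\mu(X_2)\ge1-e/3-e^3/6>0.79$. Otherwise $T$ is $\Alt(7)$, $\PSL_3(4)$ or $\PSU_4(3)$. Let $w\in Y\setminus B$ have odd order. Then $o(w)$ is $3$ or $9$, and the coset containing the cycle products has an element whose order is divisible by $7$. As the elements of order $7$ in $T$ are irrational, $\Gamma_w$ has an orbit of even length. By Lemma~\ref{lem:coset}, $w$ commutes with an involution $u$, which must lie in $B$. Since $wu$ has even order and determines $w$, at most half of the coset $wB$ has odd order. The same is true of $B$, and so $\mu(X_2)\ge1-e/6-e^3/12>0.82$.

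An element of $X_2$ with a single cycle has order divisible by $6$. It satisfies $c_X(x)\ge18$ by \eqref{eq:cycle}, unless $T=\Alt(7)$ and $a\in T$ has $c(a)=4$. In that case we have just seen that $c_Y(w)\ge6$, and \eqref{eq:stable} gives $c_X(x)\ge24$. Hence $\mu(X_2)\le1/18+\tau_7(12)/2<0.779$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:A7}
We have $T\ne\Alt(7)$.
\end{lemma}
\begin{proof}
Assume otherwise and apply Lemma~\ref{lem:top}(iv). In $\Alt(7)$, the proportions of elements of order prime to $3$, to $2$ and to $6$ are $7/9$, $5/8$ and $35/72$. In the other coset the first proportion is $1/3$.

If $X=\Sym(7)\wr\Sym(2)$, then
$$\mu(X_6)\ge\tfrac12\cdot\tfrac49+\tfrac12\big(1-(\tfrac59)^2-(\tfrac5{16})^2\big)>0.519.$$
The only elements of $X_6$ with $c_X(x)<24$ have $o(x)=c_X(x)=12$. So $\mu(X_6)\le1/12+\tau_7(4)/6<0.507$, a contradiction.

If $X=\Sigma_7{:}\Sym(2)$, then
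$$\mu(X_6)=\tfrac12\cdot\tfrac29+\tfrac14\cdot\tfrac89+\tfrac14\big(1-(\tfrac79)^2-(\tfrac58)^2+(\tfrac{35}{72})^2\big)>0.393.$$
The elements $a\in\Alt(7)$ of order divisible by $3$ are isolated with $c(a)\ge9$. An odd $a$ has $c(a)\ge5$, or is isolated with $c(a)=3$. Thus \eqref{eq:cycle} and \eqref{eq:stable} give $c_X(x)\ge30$ for all $x\in X_6$. So $\mu(X_6)\le\tau_7(5)/6<0.382$, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:L34}
We have $T\ne\PSL_3(4)$.
\end{lemma}
\begin{proof}
Assume otherwise. By Lemma~\ref{lem:top}(iii), $|Y|_2\ge8$, so $\mu(X_2)\ge1-e(T)^2/8>0.92$.

We need some facts from \cite{ATLAS}. We have $\Out(T)=\langle\iota\rangle\times\Sym(3)$, where $\iota$ is the graph-field automorphism. It fuses the two classes of elements of order $5$ and the two of order $7$. In its coset, either $c(a)\ge8$, or $c(a)=4$ and $o(a)=8$. The other involutions of $\Out(T)$ are of field type, fusing only the classes of order $5$, or of graph type, fusing only those of order $7$. Multiplication by $\iota$ interchanges the two types. Their cosets contain elements of order $14$ and $10$ respectively. The automorphisms with $c(a)\le3$ are isolated.

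Suppose that $x$ has a single cycle, with product $a$. If $a$ is of field or graph type, then $o(w)=4$ and Lemma~\ref{lem:coset} gives $c_Y(w)\ge8$. It follows from \eqref{eq:cycle} and \eqref{eq:stable} that $c_X(x)\ge16$, unless $a\in T$ has order $5$ or $7$ and $c_Y(w)=4$. As $\tau_7(8)/2<0.9$, this last case must occur. So there is an involution $w\in Y\setminus B$ with $c_Y(w)=4$.

Use $w$ to identify the two factors, so that $B\le\Out(T)\times\Out(T)$. By Lemma~\ref{lem:coset}, the involution $h$ of $C_B(w)$ fuses both pairs of classes, and so $h=(\iota,\iota)$. Let $E$ be a $w$-invariant Sylow $2$-subgroup of $B$. It is elementary abelian of order at least $4$ with $C_E(w)=\langle h\rangle$. Hence $E=\langle h,(\sigma,\sigma\iota)\rangle$ for some $\sigma$. By the proof of Lemma~\ref{lem:top}(iii), $E$ is transitive on the four $M$-classes whose coordinates have orders $5$ and $7$ respectively. This fails if $\sigma$ is of field or graph type. Therefore $E=\langle\iota\rangle\times\langle\iota\rangle$ and $B=E\times O_3(B)$, and $w$ inverts $O_3(B)$.

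It follows that the cycle products of the elements with a single cycle are uniformly distributed in $T\langle\iota\rangle$. Those with product of order $5$ or $7$ form a subset $S$ of $X_2$ with $\mu(S)=\frac14(\frac25+\frac27)=\frac6{35}$. Each of the others has order $16$ or satisfies $c_X(x)\ge32$. An element of $X_2$ with two cycles also has $c_X(x)\ge32$. Indeed, this follows from \eqref{eq:cycle} unless $c(a_1)=c(a_2)=2$, and then \eqref{eq:stable} applies with a centraliser in $Y$ of order at least $12$. Thus
$$\mu(X_2)\le 6/35+1/16+\tau_7(14)/2<0.916,$$
a contradiction.
\end{proof}

\begin{proposition}\label{prop:seven}
Hypothesis~\ref{hyp2} does not hold with $p=7$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:7b} to \ref{lem:L34}, (a) holds, $k=2$, and $T$ is not $\Alt(7)$ or $\PSL_3(4)$. So elements with two cycles have $c_X(x)\ge24$. If $T=\Omega_8^+(2)$, the only possible member of $\CC(X_2)$ below $24$ is $14$. Then $\mu(X_2)\le1/14+\tau_7(12)/2<0.8$, whereas $\mu(X_2)\ge1-e(T)^2/2>0.89$.

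For the other groups, let $x$ have a single cycle product $a$. If $a\notin T$, then $4$ divides $o(x)$ and $c_X(x)\ge4c(a)$. If $a\in T$, then $c_X(x)\ge2c(a)$, and $c_X(x)\ge4c(a)$ when $a$ is isolated and $T\ne\Sp_6(2)$. By Table~\ref{tab:simple}, the members of $\CC(X_2)$ below $20$ lie in $\{14,16\}$ for $\Alt(8)$ and $\PSU_4(3)$, in $\{16,18\}$ for $\Alt(9)$ and $\Alt(10)$, and in $\{14,18\}$ for $\Sp_6(2)$. Hence
$$\mu(X_2)\le1/14+1/16+\tau_7(10)/2<0.91.$$
By Lemma~\ref{lem:top}(iii), $|Y|_2\ge4$ for the alternating groups and $|Y|_2\ge8$ for $\PSU_4(3)$. In every case $\mu(X_2)\ge1-e(T)^2/|Y|_2>0.92$, a contradiction.
\end{proof}

\section{The prime $5$}\label{sec:five}

Now let Hypothesis~\ref{hyp2} hold with $p=5$. As $\tau_5(12)<1$, some element of $G$ has a centraliser of order at most $10$.

\begin{lemma}\label{lem:5a}
Every non-abelian chief factor of $G$ is simple.
\end{lemma}
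\begin{proof}
Otherwise we may assume that (a) holds. Suppose that $k\ge3$. By \eqref{eq:cycle}, $c_X(x)\ge12$ unless $k=3$, $T=\Alt(5)$ and $x$ has a single cycle product, of order $3$. In that case the irrational elements of order $5$ and Lemma~\ref{lem:coset} give $c_Y(w)\ge6$, so $c_X(x)\ge18$ by \eqref{eq:stable}. This contradiction shows that $k=2$.

By Lemma~\ref{lem:top}, $\mu(X_2)\ge1-\frac14(\frac34)^2>\tau_5(5)/2$. So some $g\in G$ with image $x\in X_2$ has $c_G(g)\le8$. All automorphisms with $c(a)=2$ are isolated and have order $4$; they lie in $\Sym(5)$ or $\mathrm M_{10}$. As $c_Y(w)\ge4$, we see from \eqref{eq:cycle} and \eqref{eq:stable} that $x$ has a single cycle product $a$, that $c(a)=2$ and that $C_Y(w)=\langle w\rangle$ has order $4$. An element of order $8$ in $\mathrm M_{10}$ is not conjugate to its fifth power, so Lemma~\ref{lem:coset} excludes $T=\Alt(6)$.

Hence $X=\Sym(5)\wr\Sym(2)$ and $o(x)=c_G(g)=8$. By Lemma~\ref{lem:cent}, $C_N(g)=1$, and so $|N|$ is odd. Let $S$ consist of the elements of $X_2$ whose centraliser in $X$ has order not divisible by $64$. The elements of $X_2\setminus S$ are involutions of $M$, so
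$$\mu(S)\ge1-\tfrac18(\tfrac34)^2-\tfrac12(\tfrac{16}{120})^2>0.92.$$
The members of $\CC(S)$ are even, at least $8$, and not divisible by $64$. Therefore $\mu(S)\le\tau_5(4)/2-\tau_5(1)/64<0.9$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:five}
Hypothesis~\ref{hyp2} does not hold with $p=5$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:5a}, (b) holds. A third non-abelian chief factor would give a quotient with three simple normal subgroups, in which all centralisers have order at least $16$ by \eqref{eq:cycle}. So $N$ is soluble.

Choose $g$ with $c_G(g)\le10$, and let $x$ be its image. By \eqref{eq:cycle}, either $x\in M$ and $c(a_1)=c(a_2)=3$, or $c(a_1)=c(a_2)=2$. As $|Y|\ge2$, \eqref{eq:stable} shows that the second case holds with $|Y|=2$. Since $\mathrm M_{10}$ is not rational, $X=\Sigma_5$, the $a_i$ are $4$-cycles and $c_G(g)=c_X(x)=8$. All other classes of $X$ have centralisers of order at least $12$.

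The group $X$ has two classes with centraliser order $15$, so $N\ne1$. Let $U=N/N_1$ be a chief factor of $G$ and $G_1=G/N_1$. By Lemma~\ref{lem:cent}, $|C_U(x)|\le2$, and by Lemma~\ref{lem:symp}, $U$ is not a $5$-group.

Suppose that $U$ is a $3$-group. Choose $y_i\in T_i$ such that $\langle y_i,x\rangle$ is a Frobenius group of order $20$ with kernel $\langle y_i\rangle$. As $C_U(x)=1$, each $y_i$ centralises $U$, and hence so does $M$. But $C_X(y_1y_2)\le M$, contrary to Lemma~\ref{lem:coset}(ii) in $G_1$.

So $U$ is a $2$-group and $|C_U(x)|=2$. Then $|U|\le16$ because $o(x)=4$, and $C_{G_1}(g)$ maps onto $\langle x\rangle$ by Lemma~\ref{lem:cent}. As $25$ does not divide $|\mathrm{GL}_4(2)|$, we may suppose that $T_2$ centralises $U$. The derived group $L$ of the preimage of $T_2$ is normal in $G_1$, and $|L\cap U|\le2$. If $|U|>2$, then $L\cong T_2$, so $C_L(g)$ maps onto $C_{T_2}(x)$, which is not contained in $\langle x\rangle$. Hence $|U|=2$. Now the proportion of elements of even order in $G_1$ is $1-\frac14(\frac34)^2=\frac{55}{64}>0.859$. By Lemma~\ref{lem:budget} it is at most $1/8+\tau_5(6)/2<0.859$, a contradiction.
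\end{proof}

\section{The proof of Theorem A}\label{sec:proof}

Let $R$ be the soluble radical of $G$ and $\ov G=G/R$. By Theorem~\ref{thm:factors}, $R$ is a $\{2,3,5\}$-group.

\begin{lemma}\label{lem:almost}
The group $\ov G$ is almost simple, and $p\le7$.
\end{lemma}
\begin{proof}
By Propositions~\ref{prop:eleven}, \ref{prop:seven} and \ref{prop:five}, exactly one non-abelian composition factor $T$ has order divisible by $p$. If $p=5$, there is no other non-abelian composition factor and we are done. So let $p\ge7$. Then $G$ has a Sylow $p$-subgroup $\langle y\rangle$ of order $p$, and $N_G(\langle y\rangle)$ is soluble by Lemma~\ref{lem:induct}. Fix a chief series of $G$. By the Frattini Argument the factors above $T$ are abelian. Suppose that a factor below $T$ is a power of a non-abelian simple group $T'$. Then $p$ does not divide $|\Aut(T')|$, so $y$ centralises a copy of $T'$ in this factor. By coprime action $C_G(y)$ is insoluble, which is false. Thus $\ov G$ is almost simple.

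Suppose that $p\ge11$, so that $\ov G=\Sym(n)$ with $n\ge11$. Let $q\ge7$ be a prime with $n/2<q\le n$. Applying Lemma~\ref{lem:induct} to an element of order $q$, we obtain a group $D$ which maps onto $\Sym(n-q)$. So $n-q\le3$. For $n\ge17$ there are at least three primes in $(n/2,n]$ by \cite{Ramanujan}, and this is impossible. The prime $7$ excludes $11\le n\le13$, and $11$ excludes $n=15$ and $16$.

Hence $n=14$. Taking $q=11$, we find that an element of order $11$ acts fixed-point-freely on $R$. By Thompson's theorem \cite[(40.14)]{Aschbacher}, $R$ is nilpotent, and so $R$ is a $\{2,3\}$-group by Lemma~\ref{lem:symp}. Let $S\subseteq\Sym(14)$ consist of the permutations which have a $10$-cycle or have type $(8,5,1)$, $(6,5,2,1)$ or $(6,5,3)$. Then $\mu(S)=\frac1{10}+\frac1{40}+\frac1{60}+\frac1{90}>0.152$. Every member of $\CC(S)$ is $10u$ for a $\{2,3\}$-number $u\ge3$. So $\mu(S)\le\tau_3(3)/10=0.15$, a contradiction.
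\end{proof}

From now on $T$ is the socle of $\ov G$.

\begin{lemma}\label{lem:no5}
If $p=7$, then $R$ is a $\{2,3\}$-group.
\end{lemma}
\begin{proof}
Suppose that $V$ is a chief factor of $G$ which is a $5$-group. Put $X=G/C_G(V)$, let $R_0$ be the image of $R$ in $X$, and let $y\in G$ have order $7$. By Lemma~\ref{lem:induct} and coprime action, $C_V(y)=0$. In particular $C_G(V)\le R$. As $7$ is not a Fermat prime, $y$ would have a non-zero fixed vector if it acted non-trivially on $O_2(R_0)$ or $O_3(R_0)$ \cite[(36.2)]{Aschbacher}. So $y$ centralises the Fitting subgroup of $R_0$, and hence centralises $R_0$. Therefore $R_0$ is a quotient of $C_R(y)\le\Sym(3)$, and $L=\langle y^X\rangle$ is quasisimple with $L/Z(L)\cong T$ and $Z(L)\le Z(R_0)$. In particular $|Z(L)|\le3$.

Since $C_V(y)=0$, the $5$-modular character tables in \cite{ModAtlas} show that $L$ is $\Alt(7)$ or $3^{\cdot}\Alt(7)$. So $\ov G=\Sym(7)$, and $C_R(y)$ is the whole of the group $D$ in Lemma~\ref{lem:induct}. Thus $R_0\cong\Sym(m)$ with $m\le3$, and $L=\Alt(7)$. The rational group $X/L$ contains $R_0$ with index $2$, so $X/L\cong R_0\times\Sym(2)$. Hence $X\cong\Sym(7)\times\Sym(m)$, contrary to Lemma~\ref{lem:symp}.
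\end{proof}

Let $S$ be the set of $x\in\ov G$ for which $c_{\ov G}(x)$ is a $\{2,3\}$-number. Table~\ref{tab:almost}, compiled from \cite{ATLAS}, covers the rational groups $\ov G$. Its last column contains every $\{2,3\}$-number $m<16$ for which some $x\in S$ has $o(x)$ dividing $m$ and $c_{\ov G}(x)\le m$. By Lemma~\ref{lem:budget}, no other $\{2,3\}$-number below $16$ lies in $\CC(S)$.

\begin{table}[ht]
\begin{tabular}{clcl}
\hline
$p$&$\ov G$&Lower bound for $\mu(S)$&Values $m$\\
\hline
$5$&$\Sym(5)$&$0.79$&$4,6,8,9,12$\\
&$\Sym(6)$&$0.79$&$6,8,12$\\
&$\Aut(\Alt(6))$&$0.77$&$6,8,12$\\
&$\PSU_4(2).2$&$0.79$&$8,9,12$\\
\hline
$7$&$\Sym(7)$&$0.64$&$6,8,12$\\
&$\Sym(8)$, or socle $\PSL_3(4)$ or $\PSU_4(3)$&$0.64$&$8,12$\\
&$\Sym(9)$&$0.64$&$8,9,12$\\
&$\Sym(10)$&$0.57$&$9$\\
&$\Sp_6(2)$&$0.64$&$9,12$\\
&$\Omega_8^+(2).\Sym(3)$&$0.64$&$12$\\
&$\Omega_8^+(2)$, $\Omega_8^+(2).2$&$0.49$&none\\
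\hline
\end{tabular}\vspace{2mm}
\caption{Elements whose centraliser is a $\{2,3\}$-group.}\label{tab:almost}
\end{table}

\begin{lemma}\label{lem:six}
We have $6\notin\CC(S)$.
\end{lemma}
\begin{proof}
Suppose that $\ov g\in S$ and $c_G(g)=6$. Then $\ov G$ is $\Sym(n)$ with $5\le n\le7$, or $\Aut(\Alt(6))$, in which case we set $n=6$. The group $C_G(g)$ is cyclic, and its generators are conjugate to $g$ since they have the same centraliser. So $o(g)=6$. We also have $c_{\ov G}(\ov g)=6$. By Lemma~\ref{lem:cent}, all elements of $gR$ have order $6$, whence $o(\ov g)=6$ and $C_R(g)=1$. Thus $g$ acts fixed-point-freely on every $g$-invariant section of $R$. Put $t=g^3$, $u=g^2$ and $H=\langle t^G\rangle$. Then $\ov H=\Sym(n)$ contains $\ov g$. So $g$ induces a fixed-point-free inner automorphism of $HR/H$, which gives $R\le H$.

We claim that $3$ does not divide $|R|$. The element $t$ inverts each chief factor of $G$ in $R$ which is a $3$-group, for otherwise $g$ would have a fixed point on it. Hence $R=[R,g]\le H'$ centralises these factors, and $R$ has a normal $3$-complement. If the claim is false, there is therefore such a chief factor of the form $U=R/R_1$. As $T$ centralises $U$, we have $|U|=3$, and $C_{\ov G}(U)$ is $\Alt(n)$, $\mathrm{PGL}_2(9)$ or $\mathrm M_{10}$, of index $2$ in $\ov G$. This subgroup contains a cyclic group of order $5$, $7$ or $8$ which is self-centralising in $\ov G$. That contradicts Lemma~\ref{lem:coset}(ii) in $G/R_1$, and the claim follows.

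If $n=5$, then $\langle u\rangle$ is a Sylow subgroup of $G$ and $C_G(u)$ has even order, contrary to Lemma~\ref{lem:induct}. If $n=7$, then Lemma~\ref{lem:no5} lets us apply Lemma~\ref{lem:induct} to an element of order $5$. The group $D$ has image of order $2$ in $\ov G$, so $|D\cap R|=3$, contrary to the claim.

So $n=6$. As $t$ acts fixed-point-freely on $C_R(u)$, this is a $5$-group. Since $c_{\ov G}(\ov u)=18$, the order of $C_G(u)$ is not divisible by $4$, and Lemma~\ref{lem:coset}(ii) gives $C_R(u)=1$. Thus $R$ is nilpotent, and is a $2$-group by Lemma~\ref{lem:symp}. Now $\CC(S)$ consists of $\{2,3\}$-numbers not divisible by $27$, and
$$\mu(S)\le1/6+1/8+\tau_3(12)-\tau_3(1)/27<0.7,$$
contrary to Table~\ref{tab:almost}.
\end{proof}

\begin{lemma}\label{lem:S5}
We have $\ov G=\Sym(5)$, and $\CC(S)$ contains either $4$ or both $8$ and $9$.
\end{lemma}
\begin{proof}
Suppose that $p=7$. By Lemma~\ref{lem:no5}, $\CC(S)$ consists of $\{2,3\}$-numbers. Also $\ov G\ne\Sym(9)$, since otherwise the group $D$ given by Lemma~\ref{lem:induct} for an element of order $5$ would map onto $\Sym(4)$. We have
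$$1/8+\tau_3(12)<0.639,\qquad 1/9+\tau_3(16)<0.542,\qquad\tau_3(16)<0.431.$$
Together with Lemma~\ref{lem:six}, these bounds exclude the other rows of Table~\ref{tab:almost} with $p=7$.

So $p=5$. A member of $\CC(S)$ divisible by $5$ has the form $5^ju$ with $u\ge2$ a $\{2,3\}$-number, and $u\ge32$ when $j=1$ by Lemma~\ref{lem:80}. The reciprocals of these numbers sum to at most $\tau_3(32)/5+\tau_3(2)/20<0.147$. As $0.147+\tau_3(12)+1/8<0.79$, either $\ov G=\Aut(\Alt(6))$, or $\CC(S)$ contains $4$ or both $8$ and $9$. In particular $\ov G\ne\Sym(6)$.

If $\ov G=\Aut(\Alt(6))$, the elements of even order in $S$ form a proportion $23/32>0.718$ of $\ov G$. Restricting the count above to even numbers bounds this proportion by
$$1/8+\tau_3(6)/2+\tau_3(16)/10+\tau_3(1)/40<0.702,$$
a contradiction. Suppose that $\ov G=\PSU_4(2).2$. The elements of $G$ with centraliser orders $8$ and $9$ map to elements of orders $8$ and $9$, so they act fixed-point-freely on $R$. Hence $R$ is a $5$-group, and $R=1$ by Lemma~\ref{lem:symp}. But $\PSU_4(2).2$ has two classes with centraliser order $10$.
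\end{proof}

\begin{proof}[Proof of Theorem A]
Assume Hypothesis~\ref{hyp}, so that Lemma~\ref{lem:S5} applies. We first show that there is a $2$-element $g$ with $\ov g$ a $4$-cycle and $c_G(g)\le8$. The only other element of $\Sym(5)$ over which a centraliser of order $4$ or $8$ can lie is an even involution. If this happens, Lemma~\ref{lem:cent}(ii) shows that every element over an even involution has a centraliser of order $8$. Then any $g$ over a $4$-cycle will do, as $C_G(g)\le C_G(g^2)$.

The group $\Sym(5)$ has two classes of size $20$, so $R\ne1$. If $4\in\CC(S)$, we may take $c_G(g)=4$, and then $|R|$ is odd. Otherwise there is a $3$-element $u$ with $c_G(u)=9$, and $3$ divides $|R|$. In either case $R_1=O^2(R)\ne1$. Let $W=R_1/R_2$ be a chief factor of $G$. It has odd order, and $C_W(g)=1$ by Lemma~\ref{lem:cent}.

Suppose that $R$ centralises $W$. By Lemma~\ref{lem:symp}, $W$ is a $3$-group. As $\langle \ov g\rangle$ is a complement in a Frobenius subgroup of order $20$ and $C_W(g)=1$, the group $\Alt(5)$ centralises $W$. But $\Alt(5)$ contains the centraliser in $\Sym(5)$ of a $5$-cycle, contrary to Lemma~\ref{lem:coset}(ii) in $G/R_2$.

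Hence $R\ne R_1$, so $|R|$ is even and the element $u$ exists. Its image in $\ov G$ is a $3$-cycle, and
$$9\ge c_{G/R_1}(u)=6\,|C_{R/R_1}(u)|.$$
So $u$ acts fixed-point-freely on the $2$-group $R/R_1$. Let $A$ be a minimal normal subgroup of $G/C_G(W)$ contained in the image of $R$. Then $A$ is a $\GF(2)\Sym(5)$-module with $C_A(u)=1$, and so $|A|\ge16$. The homogeneous components of $W|_A$ correspond to non-trivial characters of $A$, and there are at least four of them because $A$ acts faithfully. The element $u$ acts on $W$ with order $3$ and fixes none of these components, so it has at least two orbits on them. Therefore $|C_W(u)|\ge9$, and Lemma~\ref{lem:cent} gives $c_G(u)\ge c_{G/R_2}(u)\ge27$. This contradiction completes the proof.
\end{proof}

\end{document}
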